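\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\Hel}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\wst}{\omega_{\mathrm{st}}}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Helicity does not extend across a fixed point]
{Helicity does not extend to topological flows with a fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Arnold asked whether helicity extends to volume-preserving topological
  flows. For flows without fixed points Edtmair and Seyfaddini constructed an
  extension that is invariant under conjugation and compatible with the Calabi
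  invariant. We prove that no such extension exists, on any closed oriented
  $3$-manifold, once a single fixed point is allowed.
\end{abstract}

\maketitle


\section{Introduction\label{intro}}

Let $Y$ be a closed connected $3$-manifold with a volume form $\mu$.
A smooth vector field $X$ is {\bf exact} if its {\bf flux form} $i_X\mu$ has a
primitive $\lambda$. In \cite{arn86} Arnold showed that the {\bf helicity}
\[
\Hel(X)=\int_Y\lambda\wedge\rmd\lambda
\]
is, on the $3$-sphere, the average asymptotic linking number of the orbits.
Linking numbers make sense for continuous curves. So he asked whether helicity
can be defined for flows that are merely continuous, see
\cite[Problem 1973-23]{arn04}, \cite[Question 1.2]{edse25}, and cf.\
\cite[III, Problem 4.8]{arkh98}, \cite{ghys07}.

By a {\bf flow} we mean a continuous volume-preserving action of $\R$.
Two flows are {\bf conjugate} if they are intertwined by a homeomorphism that
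preserves volume and orientation. Let $\Sigma$ be an open disc with an area
form $\omega_\Sigma$. A {\bf flow box} is a volume- and orientation-preserving
topological embedding $j$ of
$((0,\ell)\times\Sigma,\rmd t\wedge\omega_\Sigma)$ such that the curves
$t\mapsto j(t,\zeta)$ are orbit segments. A {\bf plug} $\mathcal P$ consists of
a flow box and the isotopy $\psi_t$ of $\Sigma$ generated by a \emph{smooth}
Hamiltonian $H$ with compact support in $(0,\ell)\times\Sigma$. Inserting
$\mathcal P$ into a flow $\varphi$ means replacing these orbit segments by
$t\mapsto j(t,\psi_t(\zeta))$. The new flow is denoted by
$\varphi\#\mathcal P$. The {\bf Calabi invariant} of the plug is
\[
\Cal(\mathcal P)=2\int H\,\rmd t\wedge\omega_\Sigma\;.
\]
For smooth exact flows and smooth flow boxes one has the formula of Gambaudo
and Ghys \cite{gagh97}, which in the conventions of \cite{edse25} reads
\begin{equation}\label{gg}
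\Hel(\varphi\#\mathcal P)=\Hel(\varphi)+\Cal(\mathcal P)\;.
\end{equation}

Consider a function $\overline\Hel$ on a class of flows, with values in an
abelian group containing $\R$. In accordance with \cite{edse25} we call it an
{\bf extension of helicity} if it has three properties:
\begin{description}
\item[Normalization] $\overline\Hel=\Hel$ on smooth exact flows.
\item[Invariance] Conjugate flows have the same value.
\item[Plug formula]
  $\overline\Hel(\varphi\#\mathcal P)=\overline\Hel(\varphi)+\Cal(\mathcal P)$.
\end{description}
The last condition is a weak form of locality. It asks only that a smooth
change, made in a region where the flow is smooth, has its classical effect,
see Remark \ref{axioms}.

Helicity was extended to special classes of continuous flows by M\"uller and
Spaeth \cite{musp13}. The strongest result is due to Edtmair and Seyfaddini
\cite[Theorem 1.3]{edse25}. They constructed an extension to all exact
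topological flows \emph{without fixed points} whose orbits have measure zero.
Exactness means here that the flux class in $H^2(Y;\R)$ vanishes, which is
automatic on $S^3$. The case of flows with fixed points is left open in
\cite[Remark 1.7]{edse25}. We settle it in the negative.

\begin{thm}
  \label{mainthm}
  For every $(Y,\mu)$ there is no extension of helicity to the exact flows that
  have at most one fixed point and whose orbits have measure zero.
\end{thm}

So the hypothesis on fixed points in the theorem of Edtmair and Seyfaddini is
sharp. In fact, Invariance and the Plug formula contradict each other, and
they do so on a flow that is smooth away from its fixed point.

\begin{thm}
  \label{absorb}
  Let $o\in Y$ and $c\in\R$. There is a smooth, complete, exact vector field
  without zeros on $Y\setminus\{o\}$ whose flow $\varphi$, extended by fixing
  $o$, is conjugate to
  \[
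  \varphi\#\mathcal P_1\#\mathcal P_2\#\mathcal P_3\#\mathcal P_4
  \]
  for four successive plugs with
  $\Cal(\mathcal P_1)+\ldots+\Cal(\mathcal P_4)=c$.
\end{thm}

These results concern extensions that obey the Plug formula. They say nothing
about Arnold's other question, whether conjugate \emph{smooth} flows have the
same helicity.

One computation in the proof uses the helicity argument that Zehmisch and Ziltener
\cite{zezi13} applied to ellipsoidal shells: the helicity of a hypersurface is
intrinsic, and it measures the enclosed symplectic volume. In Section
\ref{shell} we use two plugs to pass from the inner to the outer boundary of
an ellipsoidal shell in $\R^4$. The helicity changes by twice the volume of the
shell, however small the three-dimensional volume that carries the flow. In
Section \ref{flow} we arrange infinitely many copies of both boundaries in a
chain
\[
\ldots,A,A,A,B,B,B,\ldots
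\]
Turning the last $A$ into a $B$ has the same effect as shifting the chain.

This is an Eilenberg swindle, as used for homeomorphism groups by Mather
\cite{math71}. The difficulty is that the volumes of the members must be
summable, so that the shift cannot be a conjugacy. We embed the chain in such a
way that all its members pass through one relatively compact flow box. In
Section \ref{swindle} two mutually inverse plugs in this box correct all the
volumes at once.


\section{Plugs and ellipsoidal shells\label{shell}}

Up to conjugation, inserting a plug amounts to cutting along a transverse disc
and regluing by the end map $\psi=\psi_\ell$. Every compactly supported
area-preserving diffeomorphism $\psi$ of the disc occurs. The Calabi invariant
depends only on $\psi$ and is a homomorphism. The area form of the disc is the
restriction of the flux form. It does not change if $(X,\mu)$ is replaced by
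$(X/\tau,\tau\mu)$ for a positive function $\tau$. We call this operation the
{\bf time change by $\tau$}.

Set $a=100$ and $b=100\sqrt2$, and consider the ellipsoid
\[
E=\left\{\frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}<1\right\}\subset\C^2\;.
\]
On $\partial E$ we use $\rho=\pi|z_1|^2/a\in[0,1]$ and the angles
$\vartheta_i=\arg(z_i)/2\pi\in\R/\Z$. Put
\[
z=(x,y)=\vartheta_1e_1+\vartheta_2e_2\;,\qquad e_1=(100,a)\;,\quad e_2=(100,-b)\;.
\]
Then $\partial E$ is the family of flat tori $\R^2/(\Z e_1+\Z e_2)$, indexed by
$\rho$, with the circles $\{\vartheta_2=\mathrm{const}\}$ collapsed at $\rho=0$
and the circles $\{\vartheta_1=\mathrm{const}\}$ collapsed at $\rho=1$. We give
it the vector field $\partial_x$ and the volume form
$\rmd x\wedge\rmd y\wedge\rmd\rho$, and call this {\bf model $A$}. Its flux
form is
\[
\rmd y\wedge\rmd\rho=(a\,\rmd\vartheta_1-b\,\rmd\vartheta_2)\wedge\rmd\rho
=-\wst|_{\partial E}\;.
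\]

Let $f(\rho)$ be a small smooth function with support in $(1/3,2/3)$ such that
$k:=1+\int f\neq1$. Define
\[
e_2'=e_2-\frac{bf}{a}\,e_1\;,\qquad e_1'=e_1-\frac{af}{b(1+f)}\,e_2'\;.
\]
{\bf Model $B$} is defined like model $A$, but with the lattices
$\Z e_1'+\Z e_2'$ and with angles taken in the basis $e_1',e_2'$. The
$y$-components of this basis are $(1+f)a$ and $-(1+f)b$. All tori of both
models have the same area, and the models agree for $\rho\notin(1/3,2/3)$.
As $f$ is small, the square $Q=\{|x|,|y|\leq2\}$ lies in
$\{|\vartheta_1|,|\vartheta_2|<1/10\}$ on every torus.

\begin{lem}
  \label{shelllem}
  Model $B$ arises from model $A$ by inserting two plugs. The sum $c_0$ of
  their Calabi invariants is non-zero, and it can have either sign.
\end{lem}

\begin{proof}
  Cut along the disc $\{\vartheta_2=1/2,\ \rho<3/4\}$ and reglue by the
  translation by $(bf/a)e_1$. This map is compactly supported, preserves area,
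  and is the identity near the centre. The regluing replaces $e_2$ by $e_2'$.
  In the new angles cut along $\{\vartheta_1=1/2,\ \rho>1/4\}$ and reglue by
  the translation by $e_1-e_1'$, which is a multiple of $e_2'$. This replaces
  $e_1$ by $e_1'$.

  The flux form of model $B$ is
  $(1+f)(a\,\rmd\vartheta_1-b\,\rmd\vartheta_2)\wedge\rmd\rho$. Replacing
  $\rho$ by $k^{-1}\int_0^\rho(1+f)$ identifies it with the restriction of
  $-\wst$ to $\partial(\sqrt kE)$. By Stokes's theorem, as in \cite{zezi13},
  the two helicities are $2|E|$ and $2|\sqrt kE|$, up to a common sign fixed
  by the orientation. Hence \eqref{gg} gives
  \[
  c_0=\pm2\big(|\sqrt kE|-|E|\big)=\pm(k^2-1)\,ab\;.
  \]
  Both $k>1$ and $k<1$ are possible.
\end{proof}

To compare time changes we need a quantitative form of Kolmogorov's solution
of the cohomological equation \cite{kolm53}. A bar denotes the mean value.

\begin{lem}
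  \label{cohom}
  Let $G$ be a smooth function with support in $Q$ on one of the tori of
  either model, and set $g(y)=\int_{-2}^2G(x,y)\,\rmd x$. There is a continuous
  function $U$ on the torus with $\partial_xU=G-\bar G$ and
  \[
  |U|\leq K\left(\sup_y\int_{-2}^2|G|\,\rmd x+\|g'\|_{L^1}\log^2L
  +\|g''\|_{L^1}\frac{\log L}{L}\right)
  \]
  for all $L\geq2$. The constant $K$ does not depend on $G$, $L$, or the torus.
  The function $U$ is linear in $G$ and depends continuously on $\rho$ and on
  $G\in C^2$.
\end{lem}

\begin{proof}
  Let $a'$ be the $y$-component of the first basis vector. The circle
  $\{\vartheta_2=-1/2\}$ is a cross-section with coordinate $y\in\R/a'\Z$. The
  return map is $y\mapsto y+\sqrt2a'$, and the return time is constant. The
  integral of $G-\bar G$ up to the first return is $g-\bar g$. On the
  cross-section we put
  \[
  U(y)=\sum_{m\neq0}\frac{\hat g(m)}{e^{2\pi im\sqrt2}-1}\,e^{2\pi imy/a'}\;,
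  \]
  and we extend $U$ by integrating $G-\bar G$ along the orbits. This last step
  accounts for the first term of the estimate.

  One has $\dist(m\sqrt2,\Z)\geq1/(4|m|)$ for $m\neq0$. Hence the points
  $m\sqrt2\in\R/\Z$, $0\leq m\leq M$, are $1/(4M)$-separated, and
  \[
  \sum_{0<|m|\leq M}\big|e^{2\pi im\sqrt2}-1\big|^{-1}=O(M\log M)\;.
  \]
  Now sum over dyadic ranges of $|m|$. Use $|\hat g(m)|=O(\|g'\|_{L^1}/|m|)$ for
  $|m|\leq L$ and $|\hat g(m)|=O(\|g''\|_{L^1}/m^2)$ for $|m|>L$. This gives
  the other two terms. It also shows that the series converges uniformly for
  $g$ bounded in $C^2$, whence the continuity.
\end{proof}


\section{A flow with one fixed point\label{flow}}

In this section we construct open $3$-manifolds $M_j$, $j\in\{0,1\}$, each with
two smooth flows $\varphi_{j,\pm}$ and invariant volume forms $\mu_{j,\pm}$.

We use the following way of gluing. Suppose that a divergence-free vector field
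is tangent to a boundary surface $\R\times J$, on which its flow is the
translation of the first factor. Flowing a transversal through $\{0\}\times J$
gives coordinates $(t,y,\rho)$ near the boundary $\{\rho=0\}$, in which the
field is $\partial_t$ and the volume form is $\rmd t\wedge\rmd y\wedge\rmd\rho$.
This normal form is kept if $(y,\rho)$ is replaced by
$(\beta(y),\rho/\beta'(y))$ for a diffeomorphism $\beta$. So two such manifolds
can be glued along any diffeomorphism of the curves $J$ that is compatible with
the orientations. The resulting vector field and volume form are smooth.

\subsection*{The chain}

We modify both models by collapsing fewer circles. At $\rho=0$ we collapse only
those with $\vartheta_2\in[1/4,3/4]$, and at $\rho=1$ only those with
$\vartheta_1\in[1/4,3/4]$. In other words, an open arc of each of the two closed
orbits is replaced by an annulus. We call the result a {\bf block} of type $A$
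or $B$. It is homeomorphic to $S^3$ with two open balls removed. Each boundary
sphere consists of an annulus and two {\bf poles}.

Choose a smooth function $w\geq0$ on $\R/\Z\times[0,1/2]$ minus the two points
$(\pm1/4,0)$. We require that near these points $w$ is the reciprocal of the
distance to them, and that $w=0$ where this distance is at least $1/10$. Set
\[
d=d(\rho)=\dist(\rho,\Z)\;.
\]
On a block we write $w$ for the function that equals $w(\vartheta_2,d)$ for
$\rho\leq1/2$ and $w(\vartheta_1,d)$ for $\rho\geq1/2$. It vanishes on
$Q\times[0,1]$. Before collapsing, $\partial_x/(1+w)$ is a Lipschitz vector
field, and its flow descends to the block. The poles are fixed. On each
boundary annulus the flow is the translation of $\R\times S^1$.

Glue the top annulus of one block to the bottom annulus of the next as
described above. We take for $J$ transverse circles containing
$Q\cap\{x=0\}$, and identify them so that the gluing is the identity on $Q$.
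The gluing extends continuously to the poles. Using the same gluing each time
we obtain a chain $P_j$ with a function $\rho\colon P_j\to\R$. Its block over
$[m,m+1]$ has type $A$ for $m<j$ and type $B$ for $m\geq j$.

The chain is smooth away from the poles and contains $Q\times\R$. By
Alexander's theorem the closure of the complement of $Q\times[0,1]$ in a block
is a ball. Hence there is a homeomorphism
\begin{equation}\label{product}
P_j\cong S^2\times\R
\end{equation}
which extends the product structure of $Q\times\R$ and sends the boundary
spheres of the blocks to the spheres $S^2\times\{m\}$.

\subsection*{The speed}

Fix a smooth function $\xi\colon[0,\infty)\to[0,1]$ with $\xi=1$ on $[0,1/2]$
and $\xi=0$ on $[1,\infty)$. Let $N$ be large and put
$n=n(\rho)=\sqrt{N^2+\rho^2}$. All constants in $O$-terms are independent of
$\rho$ and $N$. Define smooth functions
\[
\eps_\sigma(\rho)=\nu^{-2(1-\xi(\nu^2d))}\;,\qquad
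\nu=n(\rho+\sigma)\;,\quad d=d(\rho)\;,
\]
and abbreviate $\eps_\pm=\eps_{\pm1/2}$. Then $n^{-2}\leq\eps_0\leq1$ and
\begin{equation}\label{sym}
\eps_\sigma(\rho+1)=\eps_{\sigma+1}(\rho)\;,\qquad
\eps_\sigma(-\rho)=\eps_{-\sigma}(\rho)\;.
\end{equation}
The derivative of $\log\eps_\sigma$ with respect to $\nu$ is
$O(\nu^{-1}\log\nu)$, because $\nu^2d\leq1$ wherever $\xi'(\nu^2d)\neq0$. For
$|\sigma|\leq1$ we therefore have
\begin{equation}\label{slow}
\frac{\eps_\sigma}{\eps_0}=1+O\Big(\frac{\log n}{n}\Big)\;,
\qquad\text{and}\qquad
\eps_\sigma=1\quad\text{if }d\leq\frac1{4n^2}\;.
\end{equation}

For $0<\eps\leq1$ let
\[
\kappa_\eps(z)=\xi\Big(\frac{|z|}{\eps}\Big)\Big(\frac1{|z|}-\eps\Big)\geq0
\]
on $Q$, extended by zero. Set
\[
\tau_\pm=\eps_\pm(1+w)+\kappa_{\eps_\pm}\;.
\]
We define $\varphi_{j,\pm}$ on $P_j$ as the flow of $\partial_x/\tau_\pm$, with
volume form $\mu_{j,\pm}=\tau_\pm\,\rmd x\wedge\rmd y\wedge\rmd\rho$. This is
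compatible with the gluing, since $\eps_\pm=1$ near the integers. The vector
field is again Lipschitz on each block before collapsing, so the flow is
complete. Its fixed points are the poles and the points of the line
$\{z=0\}$. Note that
\begin{equation}\label{core}
\tau_\pm=1/|z|\qquad\text{for }|z|\leq\eps_\pm/2\;.
\end{equation}

The integral of $\tau_\pm$ over the torus at level $\rho\notin\Z$ is
\begin{equation}\label{vol}
v_\pm(\rho)=\eps_\pm W(d)+K_1\eps_\pm-K_2\eps_\pm^3\;.
\end{equation}
Here $K_1,K_2$ are constants, and $W(d)=O(|\log d|)$ is the integral of $1+w$.
The formula is the same for both types of blocks. We have $\eps_\sigma=O(n^{-2})$
unless $d=O(n^{-2})$. So a block has volume $O(n^{-2}\log n)$, and the total
volume is finite. For the same reason $\eps_0$ is integrable over $\R$.

\subsection*{The ends}

Define even functions of $\rho$ by
\[
y_0=\eps_0n^{-1/4}\;,\qquad p=\eps_0n^{-1/2}\;,\qquad r=\tfrac18\log n\;.
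\]
The odd function $s(\rho)=\int_0^\rho p$ maps $\R$ onto a bounded interval
$(-S,S)$. We introduce coordinates $(t,\eta,s)$ on a part of $Q\times\R$ by
\begin{equation}\label{chart}
y=y_0+p\eta\;,\qquad x=y\sinh t\;,\qquad s=s(\rho)\;,\qquad |t|,|\eta|\leq r\;.
\end{equation}
For large $N$ we have $y>0$ and
$|z|=y\cosh t\leq2\eps_0n^{-1/8}\leq\eps_\pm/2$ on this set. By \eqref{core},
for both signs,
\[
\partial_x/\tau_\pm=\partial_t\;,\qquad
\mu_{j,\pm}=\rmd t\wedge\rmd\eta\wedge\rmd s\;.
\]
Moreover, $r\to\infty$ as $s\to\pm S$. We remove the line $\{z=0\}$ from $P_j$
and, in these coordinates, add the two planes $\R^2\times\{\pm S\}$. The flows
and volume forms extend smoothly to them.

The resulting space is homeomorphic to $\R^2\times[-S,S]$. Indeed,
\eqref{chart} is a smooth family of embeddings of the squares $[-r,r]^2$ into
the interior of $Q\setminus\{0\}$. By the Schoenflies theorem and isotopy
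extension it extends to a continuous family of homeomorphisms
$\R^2\to S^2\setminus\{0\}$. Together with \eqref{product} this extends
$(t,\eta,s)$ to global topological coordinates.

The poles are still present. On each sphere $S^2\times\{m\}$ two orbits join the
removed point $z=0$ to the poles. Together with the poles they form two
invariant proper rays, which we remove as well. The rays are tame, because they
lie in level planes. They are pairwise disjoint and miss the set \eqref{chart}.
So they have a locally finite family of disjoint closed neighbourhoods, each a
half-space with a standard ray in its interior. Deleting such a ray does not
change the half-space up to homeomorphism relative to its boundary. Thus the
space is still $\R^2\times[-S,S]$, and now there are no fixed points.

It remains to attach two caps. By \cite{mart71} the oriented manifold $Y$
carries a positive contact form. Its Reeb field is exact for the contact volume
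and has no zeros. In a flow box with polar coordinates we replace an open orbit
segment by an annulus and make the time change by $1+w$, exactly as at the
bottom of a block. Then we delete the closure of one orbit of the annulus.
This gives a complete flow of finite volume without fixed points. The underlying
space is homeomorphic to $Y$ minus an open ball and a boundary point, and on
its boundary the flow is the translation of $\R\times\R$. We glue this cap to
$\R^2\times\{S\}$. To $\R^2\times\{-S\}$ we glue the cap obtained in the same
way from $S^3$. The caps and their gluings are the same for all four flows. The
result is $M_j$.

\begin{prop}
  \label{manifold}
  After multiplying $\mu_{j,\pm}$ by a constant, $(M_j,\mu_{j,\pm})$ is
  diffeomorphic to $(Y\setminus\{o\},\mu)$. The flow $\varphi_{j,\pm}$ is
  generated by a smooth, complete, exact vector field without zeros.
\end{prop}

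\begin{proof}
  By construction $M_j$ is homeomorphic to $Y\setminus\{o\}$ as an oriented
  manifold. In dimension three this implies that it is diffeomorphic to it
  \cite{munk60}. Two volume forms of the same finite total volume on a
  connected oriented manifold differ by a diffeomorphism \cite{grsh79}. This
  proves the first claim. Of the second only exactness remains to be checked.
  Every class in $H_2(M_j)$ is represented in the unmodified part of the first
  cap, and there the flux form is exact.
\end{proof}

Flows and homeomorphisms of a locally compact space extend continuously to its
one-point compactification. So conjugacies between the $M_j$ induce conjugacies
on $Y$.


\section{Absorbing a shell\label{swindle}}

We now compare the flows $\varphi_{1,-}$, $\varphi_{0,-}$, and $\varphi_{0,+}$.

\begin{lem}
  \label{shift}
  The flows $\varphi_{0,+}$ and $\varphi_{1,-}$ are conjugate.
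\end{lem}

\begin{proof}
  Let $T\colon P_0\to P_1$ map each block identically to the next one. It
  respects the removed line and rays. By \eqref{sym} we have
  $\tau_-\circ T=\tau_+$. So $T$ intertwines the flows and the volume forms. In
  the coordinates \eqref{chart} it keeps $t$, sends $\rho$ to $\rho+1$, and
  sends $\eta$ to
  \[
  \frac{p(\rho)}{p(\rho+1)}\,\eta+\frac{y_0(\rho)-y_0(\rho+1)}{p(\rho+1)}
  =\Big(1+O\Big(\frac{\log n}{n}\Big)\Big)\eta+O\Big(\frac{\log n}{n^{3/4}}\Big)\;,
  \]
  by \eqref{sym} and \eqref{slow}. Hence $T$ and $T^{-1}$ extend continuously by
  the identity to the planes $\R^2\times\{\pm S\}$ and to the caps.
\end{proof}

\begin{lem}
  \label{retime}
  Inserting two suitable plugs with opposite Calabi invariants into
  $\varphi_{0,-}$ gives a flow conjugate to $\varphi_{0,+}$.
\end{lem}

\begin{proof}
  Put
  \[
  D=\frac{v_+-v_-}{p}\;.
  \]
  By \eqref{slow} this function vanishes where $d\leq1/(4n^2)$. Elsewhere
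  $W(d)=O(\log n)$. So \eqref{slow} and \eqref{vol} give
  \begin{equation}\label{small}
  D=O(n^{-1/2}\log^2n)\;.
  \end{equation}
  By \eqref{sym} the function $D$ is odd. We regard it as a function of $s$ and
  extend it by zero to $|s|\geq S$. By \eqref{small} the extension is
  continuous. We take $N$ so large that $|D|<1$ and $r>2$.

  For small $\delta>0$ the coordinates $(t,\eta,s)$, continued into the caps,
  define a relatively compact flow box $(-2,2)\times\Sigma$ in $M_0$, where
  \[
  \Sigma=\{|\eta|<2,\ |s|<S+\delta\}\;.
  \]
  Choose a smooth even function $\chi\colon\R\to[0,1]$ with support in $(-1,1)$
  and integral $1$. Set $u(\eta,s)=-\frac12\chi(\eta)D(s)$. The map
  $(\eta,s)\mapsto(-\eta,-s)$ of $[-1,1]\times[-S,S]$ extends to a compactly
  supported area-preserving diffeomorphism $\psi$ of $\Sigma$. It satisfies
  $u\circ\psi=-u$.

  Insert a plug with end map $\psi$ along the disc $\{t=-1\}$. Then insert a
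  plug with end map $\psi^{-1}$ along the disc $\{t=1+u\}$, using the flow box
  $(t,\zeta)\mapsto(1+u(\zeta)+t,\zeta)$. An orbit that enters the large box at
  $\zeta\in\Sigma$ still leaves it at $\zeta$, but after the time
  \[
  4+u(\psi(\zeta))-u(\zeta)=4+\chi(\eta)D(s)\;.
  \]
  The time change $\varphi'$ of $\varphi_{0,-}$ by $1+\chi(t)\chi(\eta)D(s)$
  has the same exit points and the same transit times. Matching points with the
  same entry point and the same elapsed time gives a conjugacy between the
  plugged flow and $\varphi'$. It is the identity outside the box.

  It remains to conjugate $\varphi'$ to $\varphi_{0,+}$. On the chain
  $\varphi'$ is the flow of $\partial_x/\tau'$, where
  \[
  \tau'-\tau_+=(\eps_--\eps_+)(1+w)+G\;,\qquad
  G=\kappa_{\eps_-}-\kappa_{\eps_+}+\tau_-\,\chi(t)\chi(\eta)D\;.
  \]
  The integral of $\tau'-\tau_+$ over each torus is $v_--v_++pD=0$. We solve
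  \begin{equation}\label{eq}
  \partial_xU=\tau'-\tau_+
  \end{equation}
  by treating the two summands separately, each minus its mean.

  The first summand depends on only one of the angles, and $\partial_x$ moves
  this angle at a constant non-zero speed. Integrating in that angle gives a
  solution of mean zero and of size
  $O(|\eps_--\eps_+|W(d))=O(n^{-1}\log^2n)$.

  The function $G$ is smooth, because the singularities of the
  $\kappa_{\eps_\pm}$ cancel, and it has support in $Q$. Consider
  $\eps_0(\kappa_{\eps_-}-\kappa_{\eps_+})$ as a function of $z/\eps_0$. By
  \eqref{slow} it has support in the disc of radius $2$ and $C^2$-norm
  $O(n^{-1}\log n)$. In the last term of $G$ we have $\tau_-\rmd x=\rmd t$ along
  the orbits. Therefore
  \[
  g(y)=\int_{-2}^2G\,\rmd x
  =g_1\Big(\frac y{\eps_0}\Big)+D\,\chi\Big(\frac{y-y_0}p\Big)\;,
  \]
  where $g_1$ has support in $[-2,2]$ and $C^2$-norm $O(n^{-1}\log n)$. With
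  \eqref{small} we get
  \[
  \sup_y\int_{-2}^2|G|\,\rmd x+\|g'\|_{L^1}=O(n^{-1/2}\log^2n)\;,\qquad
  \|g''\|_{L^1}=O(1/p)=O(n^{5/2})\;.
  \]
  We apply Lemma \ref{cohom} with $L=n^3$ and add the two solutions. This yields
  a solution of \eqref{eq} with
  \[
  U=O(n^{-1/2}\log^4n)\;.
  \]
  It depends continuously on $\rho$ and vanishes for $\rho$ near the integers.
  It tends to zero uniformly as $|\rho|\to\infty$. Hence $U$ extends by zero to
  a continuous function on $M_0$.

  Define $h(q)=\varphi_{0,+}^{U(q)}(q)$. Suppose that an orbit segment from $q$
  to $q'$ takes the time $t'$ under $\varphi'$ and the time $t_+$ under
  $\varphi_{0,+}$. Then $U(q')-U(q)=t'-t_+$. On the tori this is \eqref{eq}, and
  elsewhere both sides vanish. Consequently,
  \[
  h(q')=\varphi_{0,+}^{U(q')+t_+}(q)=\varphi_{0,+}^{t'}(h(q))\;.
  \]
  So $h$ intertwines the flows. It is a homeomorphism with inverse
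  $q\mapsto(\varphi')^{-U(q)}(q)$. It maps each orbit to itself and pulls
  $\tau_+\rmd x$ back to $\tau'\rmd x$ along it. By Fubini's theorem $h$
  matches the two volumes. It preserves the orientation, being the identity on
  the caps.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{absorb}}]
  We may assume $c\neq0$. Let $\varphi=\varphi_{1,-}$, viewed as a flow on $Y$
  by Proposition \ref{manifold}. The block of $P_1$ over $[0,1]$ has type $A$.
  The two discs of Lemma \ref{shelllem} lie in its interior and miss
  $Q\times[0,1]$. Their area forms are not affected by the time change. Where
  the regluing maps differ from the identity, $\tau_-$ depends only on $\rho$.
  So inserting these two plugs turns the block into one of type $B$, with
  $\tau_-$ given by the same formula. That is, it turns $\varphi_{1,-}$ into
  $\varphi_{0,-}$. The Calabi invariants add up to $c_0$.

  By Lemma \ref{retime} two further plugs, of total Calabi invariant zero, lead
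  to a flow conjugate to $\varphi_{0,+}$. By Lemma \ref{shift} this flow is
  conjugate to $\varphi$.

  Finally, multiplying the volume form or the vector field by a positive
  constant multiplies all Calabi invariants by its square. Since $c_0$ can have
  either sign, we can arrange that their sum is $c$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mainthm}}]
  Take $\varphi$ from Theorem \ref{absorb} with $c\neq0$. This flow and the four
  flows obtained by inserting the plugs are exact, have $o$ as their only fixed
  point, and have orbits of measure zero. Invariance and the Plug formula give
  \[
  \overline\Hel(\varphi)
  =\overline\Hel(\varphi\#\mathcal P_1\#\mathcal P_2\#\mathcal P_3\#\mathcal P_4)
  =\overline\Hel(\varphi)+c\;,
  \]
  which is impossible.
\end{proof}

\begin{rem}
  \label{axioms}
  The conclusion does not depend on how the Plug formula is phrased.

  (1) In \cite{edse25} flow boxes have length $\ell=1$. After multiplying the
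  vector field by a small constant, all four plugs fit into such boxes.

  (2) It suffices to assume the formula for smoothly embedded flow boxes. Only
  the fourth box is not smooth. It is the image of a smooth one under the shear
  $(t,\zeta)\mapsto(t+u(\zeta),\zeta)$. Extend the shear to a homeomorphism with
  compact support in $(0,2)\times\Sigma$. Since $\int u=0$, the two regions
  before and after the box keep their total volumes. By the theorem of Oxtoby
  and Ulam \cite{oxul41}, applied to each region relative to its boundary, the
  extension can be made volume-preserving. So Invariance reduces the fourth plug
  to a smooth one.

  (3) It also suffices to assume that
  $\overline\Hel(\varphi\#\mathcal P)-\overline\Hel(\varphi)$ depends only on
  $(\Sigma,\omega_\Sigma,\psi)$. This is called plug homogeneity in
  \cite{edse25}. Inserting the same plug into a smooth flow, one recovers the
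  Plug formula from Normalization and \eqref{gg}.
\end{rem}


\end{document}
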